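\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}

\title[Sharp regularity for autonomous elliptic systems]{Sharp H\"older regularity for autonomous elliptic systems and the critical ellipticity ratio in Hilbert's nineteenth problem}
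\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Autonomous elliptic system, sharp H\"older regularity, Hilbert's nineteenth problem, singular minimizer, Mellin symbol}

\begin{document}
\begin{abstract}
Let $u:\Omega\subset\R^n\to\R^N$ solve an autonomous elliptic system $\diver A(Du)=0$. We compute the optimal H\"older exponent in terms of $n$ and the ellipticity constant, when $N$ is unrestricted. The estimate holds at the endpoint, and the exponent is optimal already for minimizers of uniformly convex integrals. In particular, we find in every dimension the exact ellipticity ratio below which Hilbert's nineteenth problem for systems has a positive answer. For $n=3$ this ratio is $9+4\sqrt5$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Hilbert's nineteenth problem concerns the smoothness of minimizers of regular variational integrals. The basic case is $\int F(Du)\dd x$, where $u:\Omega\subset\R^n\to\R^N$ and
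\begin{equation}\label{eq:convex}
\lambda I\le D^2F\le\Lambda I,\qquad 0<\lambda<\Lambda,
\end{equation}
in the sense of distributions. For smooth $F$, minimizers are smooth if $n=2$, by the work of Morrey \cite{Morrey}, and if $N=1$, by the work of De Giorgi \cite{DG57} and Nash \cite{Nash}. Ne\v{c}as \cite{Necas} found a singular minimizer in high dimensions. \v{S}ver\'ak and Yan \cite{SY00,SY02} constructed non-Lipschitz minimizers for $n\ge3$ and unbounded ones for $n\ge5$. See \cite{MS} for examples with few components and \cite{Mingione} for a survey.

If $\Lambda/\lambda$ is close to one, the Euler--Lagrange system is a perturbation of the Laplace equation and singularities do not occur. Each dimension $n\ge3$ therefore has a critical ratio at which they first appear. We compute this ratio, and more generally the optimal H\"older exponent as a function of the ellipticity.

We consider weak solutions $u\in W^{1,2}_{\loc}(\Omega,\R^N)$ of
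\begin{equation}\label{eq:system}
\diver A(Du)=0,
\end{equation}
where $K>1$ and $A:\R^{N\times n}\to\R^{N\times n}$ satisfies
\begin{equation}\label{eq:ellipticity}
|P-P'|^2+|A(P)-A(P')|^2\le(K+K^{-1})\langle P-P',A(P)-A(P')\rangle
\end{equation}
for all $P,P'$. This is the ellipticity condition of Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK}. If $F$ satisfies \eqref{eq:convex}, then $A=DF/\sqrt{\lambda\Lambda}$ satisfies \eqref{eq:ellipticity} with $K=\sqrt{\Lambda/\lambda}$, and the local minimizers are exactly the weak solutions.

Each derivative of a minimizer solves a linear system with measurable coefficients. For such systems the sharp condition of Cordes type \cite{Cordes} is due to Koshelev. It has the following consequence.

\begin{theoremA}[{\cite{Koshelev}}]
Let $n\ge3$ and let $F$ satisfy \eqref{eq:convex}. Local minimizers have H\"older continuous gradients if
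\[
\frac{\Lambda-\lambda}{\Lambda+\lambda}\sqrt{1+\frac{(n-2)^2}{n-1}}<1.
\]
\end{theoremA}

For linear systems this condition cannot be relaxed, as examples of De Giorgi's type \cite{DG68} show. To our knowledge, it is also the best available condition on $\Lambda/\lambda$ alone for minimizers. However, the linear theory does not see that its solutions are the derivatives of one map. For a single equation in the plane, it was discovered in \cite{ACFJK} that this compatibility improves the classical exponent $1/K$. Huang and Zhu then proved the sharp result conjectured there.

\begin{theoremB}[{\cite{HZ}}]
If $n=2$ and $N=1$, solutions of \eqref{eq:system} under \eqref{eq:ellipticity} are in $C^{1,3/(2K+1)}_{\loc}$, and no larger exponent is valid in general.
\end{theoremB}

Our first result measures the effect of compatibility for systems in higher dimensions.

\begin{theorem}\label{thm:hilbert}
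Let $n\ge3$, and put
\[
\varkappa=\frac{\Lambda-\lambda}{\Lambda+\lambda}\sqrt{1+\frac{2n(n-2)^2}{3(n^2-1)}},\qquad N_n=\frac{n(n+3)}2-1.
\]
\begin{enumerate}
\item[(i)] If $\varkappa<1$, then for every $N$ and every $F$ satisfying \eqref{eq:convex}, all local minimizers have H\"older continuous gradients. They are smooth if $F$ is smooth.
\item[(ii)] If $\varkappa=1$ and $N\ge N_n$, some $F$ satisfying \eqref{eq:convex} has a Lipschitz minimizer which is not $C^1$.
\item[(iii)] If $\varkappa>1$ and $N\ge N_n$, some $F\in C^\infty$ satisfying \eqref{eq:convex} has a minimizer which is not locally Lipschitz.
\end{enumerate}
\end{theorem}

For $n=3$ the critical value of $\Lambda/\lambda$ is $9+4\sqrt5\approx17.94$, whereas Theorem~A requires $\Lambda/\lambda<5+2\sqrt6\approx9.90$.

Theorem~\ref{thm:hilbert} follows from a formula for the optimal exponent. Let $\ell_m=m(m+n-2)$. For $1-n/2<a<1$ and $t>0$, define
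\begin{equation}\label{eq:rho}
\varrho_1=\frac{t(n+a)^2}{2n+ta^2},\qquad
\varrho_m=\frac{\ell_{m-1}+ta^2}{\ell_{m+1}+ta^2}\left(\frac{m+n-1+a}{m-1-a}\right)^2\quad(m\ge2),
\end{equation}
and
\begin{equation}\label{eq:Theta}
\theta_m(a,t)=\frac{\sqrt{\ell_m}}{2m+n-2}\bigl(\varrho_m^{1/2}-\varrho_m^{-1/2}\bigr),\qquad
\Theta(a)=\min_{t>0}\max\{-\theta_1,\theta_2,\theta_3\}.
\end{equation}
Put $a_n=\max\{-1,1-n/2\}$. By Lemma~\ref{lem:Theta}, $\Theta$ is continuous and strictly increasing on $(a_n,1)$. Its range there is $(0,\infty)$ if $n\le4$ and $(\Theta(-1),\infty)$ if $n\ge5$. Set $K_n^*=\infty$ in the first case. In the second, let $K_n^*>1$ solve $2K/(K^2-1)=\Theta(-1)$. For $1<K<K_n^*$, define $\gamma=\gamma(n,K)\in(a_n,1)$ by
\begin{equation}\label{eq:gamma}
\Theta(\gamma)=\frac{2K}{K^2-1}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $1<K<K_n^*$. Every weak solution of \eqref{eq:system} under \eqref{eq:ellipticity} satisfies
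\[
u\in C^{1,\gamma}_{\loc}\ \text{ if }\gamma>0,\qquad
Du\in\mathrm{BMO}_{\loc}\ \text{ if }\gamma=0,\qquad
u\in C^{0,1+\gamma}_{\loc}\ \text{ if }\gamma<0.
\]
For $N$ large, depending only on $n$, the following hold.
\begin{enumerate}
\item[(i)] The exponent is optimal. Some $F$ with $K^{-1}I\le D^2F\le KI$ has a nonaffine minimizer which is homogeneous of degree $1+\gamma$.
\item[(ii)] The range of $K$ is optimal. If $n\ge5$ and $K=K_n^*$, some such $F$ has a discontinuous minimizer. If $K>K_n^*$, some such $F\in C^\infty$ has an unbounded minimizer.
\end{enumerate}
\end{theorem}

Thus $(K_n^*)^2$ is the critical ratio for continuity of minimizers. For $n=5$ it is approximately $120$. The optimality assertions concern the class of all systems, and we make no such claim for small $N$.

The regularity assertion rests on an energy estimate in which the field $A$ no longer appears. Call a pair $X=(p,\sigma)$ of $\R^{N\times n}$-valued functions \emph{compatible} if the rows of $p$ are curl-free and the rows of $\sigma$ are divergence-free. The main example is $(Du,A(Du))$. Put
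\begin{equation}\label{eq:Q}
Q(X)=|p|^2+|\sigma|^2-(K+K^{-1})\langle p,\sigma\rangle,
\end{equation}
and write $Q(X,X')$ for the associated symmetric bilinear form.

\begin{theorem}\label{thm:directional}
Let $n\ge2$ and $1<K<K_n^*$. Let $X\in W^{1,2}_{\loc}(\Omega)$ be compatible, and assume that almost everywhere
\begin{equation}\label{eq:directional}
Q(\partial_eX)\le0\qquad\text{for all }e\in\R^n.
\end{equation}
Then, for concentric balls $B_r\subset B_R\Subset\Omega$,
\begin{equation}\label{eq:decay}
\int_{B_r}|DX|^2\dd x\le C_{n,K}\Bigl(\frac rR\Bigr)^{n-2+2\gamma}\int_{B_R}|DX|^2\dd x.
\end{equation}
\end{theorem}

We outline the argument. We integrate \eqref{eq:directional} against a power of $|x|$, with weight $1$ for the tangential directions and weight $t$ for the radial direction. Spherical harmonics and the Mellin transform reduce the integral to a family of $2\times2$ matrices. For the right value of $t$ these are all nonnegative. They degenerate at radial frequency zero in degree one and in degree two or three. To reach the endpoint, we let the power and the parameter $t$ vary slowly with $\log|x|$.

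The same degenerate modes produce the examples. Place a degree-one mode and a higher mode in separate components. With a suitable ratio of amplitudes, \eqref{eq:directional} becomes an equality in every direction. Condition \eqref{eq:ellipticity} between distinct points then reduces to the sign of a cubic or quartic polynomial, and convex duality gives the integrand.

The use of all directional inequalities at once comes from \cite{ACFJK}. From \cite{HZ} we take the use of a Mellin symbol for a quadratic consequence of them, the averaging over centers, and the formulation of the endpoint estimate on annuli. Weighted estimates by spherical harmonics go back to \cite{Cordes,Koshelev}. Taken separately, the degree-one map in our examples is De Giorgi's \cite{DG68}, and the degree-two map is that of \cite{SY00,SY02}, which descends from \cite{Necas}. The interpolation inequality used to construct $F$ is that of \cite{THG}. The new ingredients are the direction-dependent weight, the determination of its critical modes, and the combination of two modes which shows that the estimate loses nothing.

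We record two consequences. The first shows that the exponent in Theorem~B does not persist for systems.

\begin{corollary}\label{cor:beltrami}
Let $\HH:\C^N\to\C^N$ be Lipschitz with constant $0<k<1$, and let $K=(1+k)/(1-k)$. Every $W^{1,2}_{\loc}$ solution of $f_{\bar z}=\HH(f_z)$ is in $C^{1,\gamma}_{\loc}$ with $\gamma=\gamma(2,K)$. This exponent is optimal for $N\ge4$. It satisfies $\gamma<3/(2K+1)$ and
\[
k^2(3+\gamma)^2\bigl[(2+\gamma)^2+3k^2\gamma^2\bigr]=(1-\gamma)^2\bigl[9(2+\gamma)^2-5k^2\gamma^2\bigr].
\]
\end{corollary}

The second is a Liouville theorem. Its growth rate is sharp by Theorem~\ref{thm:main}(i).

\begin{corollary}\label{cor:entire}
Let $1<K<K_n^*$. A solution of \eqref{eq:system} in $\R^n$, under \eqref{eq:ellipticity}, is affine if $|u(x)|=o(|x|^{1+\gamma})$ as $|x|\to\infty$.
\end{corollary}

Section~\ref{sec:preliminaries} computes the symbol and locates its zeros. Section~\ref{sec:proofs} proves Theorem~\ref{thm:directional}, constructs the extremal minimizers, and deduces the remaining statements.

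\section{Preliminaries and the weighted quadratic form}\label{sec:preliminaries}

Positive constants $c,C$ depend only on $n$ and $K$ unless stated otherwise.

\subsection{Directional inequalities and cutoffs}

\begin{lemma}\label{lem:difference}
Let $u\in W^{1,2}_{\loc}(\Omega,\R^N)$, and let $X=(Du,\sigma)\in L^2_{\loc}$ be compatible. Assume that $Q(X(x)-X(y))\le0$ for all $x,y$ in a set of full measure. Then $X\in W^{1,2}_{\loc}$, \eqref{eq:directional} holds, and
\begin{equation}\label{eq:caccioppoli}
\int_{B_R}|DX|^2\dd x\le CR^{-2}\int_{B_{2R}}|Du|^2\dd x\qquad(B_{2R}\Subset\Omega).
\end{equation}
\end{lemma}
\begin{proof}
Let a superscript $h$ denote a difference quotient in the direction $e$. Then $Q(X^h)\le0$. Testing $\diver\sigma^h=0$ with $\zeta^2u^h$, where $\zeta$ is a cutoff, gives
\[
\int\zeta^2|X^h|^2\le C\int\zeta^2\langle Du^h,\sigma^h\rangle\le C\int\zeta|\nabla\zeta||u^h||X^h|.
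\]
Hence $X\in W^{1,2}_{\loc}$ and \eqref{eq:caccioppoli} holds. Since $X^h\to\partial_eX$ in $L^2_{\loc}$, we obtain \eqref{eq:directional} for a countable dense set of directions, and then for all directions by continuity.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $X\in W^{1,2}(B_R)$ be compatible. There is a compatible $\widetilde X\in W^{1,2}(\R^n)$, supported in $\overline{B_R}$, such that $D\widetilde X=DX$ in $B_{R/2}$ and $\|D\widetilde X\|_2\le C\|DX\|_{L^2(B_R)}$.
\end{lemma}
\begin{proof}
Assume that $R=1$ and that $X$ has mean zero. Choose $\zeta\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. Write $p=Dv$, where $v$ has mean zero, and set $\widetilde p=D(\zeta v)$. The function $\diver(\zeta\sigma)=\sigma\nabla\zeta$ has integral zero on $B_1\setminus\overline{B_{1/2}}$. By Bogovski\u{\i}'s theorem \cite[Theorem III.3.1]{Galdi}, it equals $\diver\sigma_0$ for some $\sigma_0\in W^{1,2}_0(B_1\setminus\overline{B_{1/2}})$ with $\|D\sigma_0\|_2\le C\|\sigma\nabla\zeta\|_2$. Set $\widetilde\sigma=\zeta\sigma-\sigma_0$. The bound follows from Poincar\'e's inequality.
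\end{proof}

\subsection{Spherical harmonics and the Mellin symbol}\label{subsec:symbol}

The form $Q$ is a sum over rows, so we take $N=1$ here. Write $x=e^s\omega$ with $\omega\in S^{n-1}$. We denote $\partial_s$ by $\partial$ or by a prime, and the spherical gradient by $\nabla_S$. The sphere carries its normalized measure. For the facts about spherical harmonics used below, see \cite[Chapter IV]{SteinWeiss}.

Let $Y$ be a real spherical harmonic of degree $m\ge1$ and norm one. Put $M=m+n-2$ and $L=m+M$, so that $\ell_m=mM$. The fields
\[
E^-=\frac{mY\omega+\nabla_SY}{\sqrt{mL}},\qquad E^+=\frac{-MY\omega+\nabla_SY}{\sqrt{ML}}
\]
are orthonormal. They are multiples of the restrictions of $\nabla(|x|^mY)$ and $\nabla(|x|^{-M}Y)$ to the sphere. Hence the Cartesian components of $E^\pm$ are spherical harmonics of degree $m\pm1$.

As $Y$ runs through an orthonormal basis, $L^2(S^{n-1},\R^n)$ splits orthogonally into the planes spanned by $E^\pm$, the line $\R\omega$, and the space $\mathcal T$ of tangential divergence-free fields. The planes and the line are spanned by eigenfields of the componentwise spherical Laplacian. The splitting is therefore orthogonal for the Dirichlet form as well.

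Let $X=(p,\sigma)$ be smooth and compatible on $\R^n$. Then $p$ has no component in $\mathcal T$, and $\sigma$ has no component in $\R\omega$. In the plane associated with $Y$, compatibility says that the components of $p$ and $\sigma$ are
\begin{equation}\label{eq:potentials}
(\varphi'+\varphi)Y\omega+\varphi\nabla_SY,\qquad
\ell_m^{1/2}\psi Y\omega+\ell_m^{-1/2}\bigl(\psi'+(n-1)\psi\bigr)\nabla_SY
\end{equation}
for some functions $\varphi(s),\psi(s)$. Their coordinates $X_\pm=(p_\pm,\sigma_\pm)$ along $E^\pm$ are
\begin{equation}\label{eq:coordinates}
\begin{aligned}
p_-&=\sqrt{m/L}\,(M+1+\partial)\varphi,&\qquad p_+&=\sqrt{M/L}\,(m-1-\partial)\varphi,\\
\sigma_-&=\sqrt{M/L}\,(M+1+\partial)\psi,&\qquad \sigma_+&=-\sqrt{m/L}\,(m-1-\partial)\psi.
\end{aligned}
\end{equation}
Set $Z=(\sqrt{\ell_{m-1}}X_-,\sqrt{\ell_{m+1}}X_+,X_-',X_+')$. This mode contributes $|Z|^2$ to the spherical mean of $|x|^2|DX|^2$. It contributes
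\[
q_t(Z)=\ell_{m-1}Q(X_-)+\ell_{m+1}Q(X_+)+tQ(X_-')+tQ(X_+')
\]
to the spherical mean of $Q(\nabla_SX)+tQ(\partial X)$, where the first term is summed over an orthonormal tangent frame.

For $m\ge2$ put $y=(\varphi,\psi)$. For $m=1$ we have $\ell_0=0$, so $Z$ depends only on $y=(\varphi',\psi')$. In both cases
\[
Z=\LL_m(\partial)y,
\]
where $\LL_m$ is a matrix polynomial of degree $j=\min\{m,2\}$ whose coefficient of $\partial^i$ is $O(m^{j-i})$. Constant fields have $m=1$. Thus $y$ and its derivatives are $O(e^s)$ as $s\to-\infty$.

Let $\mu=a+i\xi$ and $\tau_\pm=\ell_{m\pm1}+t|\mu|^2$. Define
\begin{equation}\label{eq:GH}
\begin{aligned}
G_1&=t|n+\mu|^2,&\qquad H_1&=2n+t|\mu|^2,\\
G_m&=\tau_-|M+1+\mu|^2,&\qquad H_m&=\tau_+|m-1-\mu|^2\qquad(m\ge2).
\end{aligned}
\end{equation}
By \eqref{eq:coordinates}, the Hermitian form $y\mapsto q_t(\LL_m(\mu)y)$ has the real matrix
\begin{equation}\label{eq:symbol}
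S_m(\mu,t)=\frac1L
\begin{pmatrix}
mG_m+MH_m&-\frac{K+K^{-1}}2\sqrt{\ell_m}\,(G_m-H_m)\\[1mm]
-\frac{K+K^{-1}}2\sqrt{\ell_m}\,(G_m-H_m)&MG_m+mH_m
\end{pmatrix}.
\end{equation}
Extend \eqref{eq:Theta} to complex $\mu$ by putting $\varrho_m=G_m/H_m$. The identity
\[
(mG+MH)(MG+mH)=\ell_m(G-H)^2+L^2GH
\]
gives
\begin{equation}\label{eq:determinant}
\tr S_m=G_m+H_m,\qquad
\det S_m=G_mH_m\left(1-\Bigl(\frac{K^2-1}{2K}\Bigr)^2\theta_m(\mu,t)^2\right).
\end{equation}

\subsection{The critical modes}

In this subsection, constants may depend on $a$. Write
\begin{equation}\label{eq:notation}
\begin{gathered}
b=a+\frac n2-1>0,\qquad h=1-(1+b)t,\qquad w=ta^2,\qquad\nu=-a(n+a),\\
d=d_m=(m-1)(M+1)=\ell_m-(n-1).
\end{gathered}
\end{equation}
We have $\tau_+-\tau_-=2L$ and $|M+1+\mu|^2-|m-1-\mu|^2=2L(1+b)$. It follows that $G_m-H_m=2L(bd-h|\mu|^2)$ for $m\ge2$, while $G_1-H_1=-2nh$. Hence
\begin{equation}\label{eq:theta}
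\theta_1=-\frac{2h\sqrt{n-1}}{\sqrt{G_1H_1}},\qquad
\theta_m=\frac{2\sqrt{\ell_m}\,(bd-h|\mu|^2)}{\sqrt{G_mH_m}}\quad(m\ge2).
\end{equation}
At $\xi=0$, expansion gives $(M+1+a)(m-1-a)=d+\nu$ and
\begin{equation}\label{eq:Pi}
\tau_-\tau_+=\Pi(d):=(d+w+n-2)^2-(n-2)^2+4w\ge d(d+2n-4).
\end{equation}
If $a_n<a<0$, then $n\ge3$ and $0<\nu\le n-1$.

\begin{lemma}\label{lem:Theta}
Let $1-n/2<a<1$.
\begin{enumerate}
\item[(i)] There is a unique $t=t(a)\in(0,1/(1+b))$ with $-\theta_1=\max\{\theta_2,\theta_3\}$. The common value is $\Theta(a)>0$. Both $t$ and $\Theta$ are continuous in $a$.
\item[(ii)] If $a>a_n$, there is $\beta\in\R$ such that $-\theta_1,\theta_2,\theta_3$, evaluated at $(a-\eta,t(a)+\beta\eta)$, have negative derivatives at $\eta=0$.
\item[(iii)] $\Theta$ is strictly increasing on $(a_n,1)$ and tends to $\infty$ as $a\to1$. If $n\le4$, it tends to $0$ as $a\to a_n$.
\end{enumerate}
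\end{lemma}
\begin{proof}
By \eqref{eq:rho}, $-\theta_1$ is strictly decreasing in $t$, while $\theta_2,\theta_3$ are nondecreasing. As $t\to0$, the first tends to $+\infty$ and the others stay bounded. At $t=1/(1+b)$ we have $h=0$, so $\theta_1=0<\theta_2$. This proves (i). In particular, $0<h<1$, and $w\le1$ when $|a|<1$.

For (ii), parametrize by $a$ the level curve of $\varrho_1$ through $(a,t(a))$. On this curve $w/(2n+w)=\varrho_1a^2/(n+a)^2$. Differentiation gives, for $m\ge2$,
\[
\frac{\mathrm dw}{\mathrm da}=\frac{at(2n+w)}{n+a},\qquad
\frac{\mathrm d}{\mathrm da}\log\varrho_m=2L\left(\frac1{\Pi(d)}\frac{\mathrm dw}{\mathrm da}+\frac1{d+\nu}\right).
\]
The second derivative displayed is positive if $a\ge0$. If $a<0$, then $|\mathrm dw/\mathrm da|\le(2n+1)/(n-1)\le7/2$. Also $d\ge4$, so $\Pi(d)\ge4(d+n-1)\ge4(d+\nu)$. It is therefore positive in this case too. Moving along the tangent toward smaller $a$ decreases $\theta_2$ and $\theta_3$ and leaves $\theta_1$ stationary. A small additional increase of $t$ proves (ii).

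By (ii), $\Theta(a-\eta)<\Theta(a)$ for small $\eta>0$. The minimum of $\Theta$ on a compact subinterval of $(a_n,1)$ is thus attained only at its left endpoint, which gives strict monotonicity. As $a\to1$, $\varrho_2\to\infty$ uniformly in $t$. Finally, if $n\le4$, the choice $t=1/(1+b)$ in \eqref{eq:theta} shows that $\Theta(a)=O(b)$ as $a\to a_n$.
\end{proof}

The next lemma shows that the three modes in \eqref{eq:Theta} dominate all others.

\begin{lemma}\label{lem:modes}
Let $a_n<a<1$, $t=t(a)$ and $\Theta=\Theta(a)$. For all $\xi\in\R$,
\begin{equation}\label{eq:gap}
1-\frac{\theta_m(a+i\xi,t)^2}{\Theta^2}\ge
\begin{cases}
c\min\{\xi^2,1\},&1\le m\le3,\\
c,&m\ge4.
\end{cases}
\end{equation}
Moreover, $\theta_2(a,t)$ and $\theta_3(a,t)$ are positive, and $\theta_3(a,t)<\theta_2(a,t)$ if $a\ge0$.
\end{lemma}
\begin{proof}
\emph{Step 1: dependence on $\xi$.} Both $G_m$ and $H_m$ increase with $\xi^2$. If $m=1$, or if $m\ge2$ and $\theta_m(a+i\xi,t)\ge0$, then \eqref{eq:theta} gives
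\begin{equation}\label{eq:xi}
\theta_m(a+i\xi,t)^2\le\theta_m(a,t)^2\,\frac{(M+1+a)^2}{(M+1+a)^2+\xi^2}.
\end{equation}

\emph{Step 2: negative values.} Let $m\ge2$ and $\theta_m=\theta_m(\mu,t)<0$. We claim that $|\theta_m|<\Theta$. Put $\rho=|\mu|^2$. Then $0<h\rho-bd\le h(\rho-bd)$. Since $b\ge a$ and $b>0$,
\[
|m-1-\mu|^2-(\rho-bd)=(m-1)\bigl(m-1-2a+b(M+1)\bigr)\ge0.
\]
Thus $(h\rho-bd)^2\le h^2\rho\,|m-1-\mu|^2$. We also have $\tau_->t\rho$ and $\tau_+\ge\ell_{m+1}$. Using $\rho>bd$,
\[
|M+1+\mu|^2=\rho+(M+1)(M+1+2a)>(1+b)\ell_{m+1}.
\]
Let $w_0=a^2/(1+b)\ge w$, so that $(n+a)^2=(1+b)(2n+w_0)$. From \eqref{eq:theta} we obtain
\[
\theta_m^2<\frac{4h^2}{t(1+b)}\,\frac{\ell_m}{\ell_{m+1}^2},\qquad
\Theta^2=\theta_1(a,t)^2\ge\frac{4h^2}{t(1+b)}\,\frac{n-1}{(2n+w_0)^2}.
\]
The quotient $\ell_{m+1}^2/\ell_m=\frac{(m+1)^2}m\frac{(M+1)^2}M$ increases with $m$. It therefore suffices to check the case $m=2$, namely
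\[
2n(2n+w_0)^2\le9(n-1)(n+1)^2.
\]
For $n=2,3$ this holds because $w_0\le1/2$. For $n\ge4$ it holds because $w_0\le1$ and $n^3+n^2-11n-9>0$.

\emph{Step 3: dependence on $m$ at $\xi=0$.} Put $\delta=ha^2/b$. For $m\ge2$, the number $\theta_m(a,t)$ has the sign of $d_m-\delta$, and
\[
\theta_m(a,t)^2=4b^2g(d_m),\qquad g(d)=\frac{(d+n-1)(d-\delta)^2}{\Pi(d)(d+\nu)^2}.
\]
Regard $d\ge d_2=n+1$ as a real variable. Write $\ell=d+n-1$ and $v=d+w+n-2$, so that $3\le v\le\ell$. Then
\begin{equation}\label{eq:logderivative}
\frac{g'(d)}{g(d)}=\frac1\ell+\frac2{d-\delta}-\frac2{d+\nu}-\frac{2v}{v^2-(n-2)^2+4w}.
\end{equation}
If $a\ge0$, then $\delta\le a\le-\nu$ and $d+\nu>0$. The two middle terms have a nonpositive sum, and $v^2+4w<2v\ell$. Hence $g$ is strictly decreasing for $d\ge d_2$.

Suppose that $a<0$. We first bound $\delta$. Choose $m\in\{2,3\}$ with $\theta_m(a,t)=\Theta$. Then $d_m>\delta$, and \eqref{eq:Pi} gives $g(d_m)\le d_m/(d_m+\nu)^2\le1/(4\nu)$. On the other hand,
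\[
\Theta^2=\theta_1(a,t)^2=\frac{4b^2(n-1)\delta^2}{\nu^2w(2n+w)}.
\]
It follows that $4\delta^2\le w(2n+w)$. Since $w\le\min\{1,2/(n-2)\}$, we conclude that $\delta\le3/2$.

Now let $d\ge d_3$, that is, $\ell\ge3n+3$. The first three terms in \eqref{eq:logderivative} have sum at most
\[
\frac2{\ell-n-1/2}-\frac1\ell\le\frac1\ell\Bigl(2-\frac3{4n+5}\Bigr).
\]
The last fraction is at least
\[
\frac{2v}{v^2+3}\ge\frac{2\ell}{\ell^2+3}=\frac1\ell\Bigl(2-\frac6{\ell^2+3}\Bigr).
\]
Since $\ell^2+3>8n+10$, the function $g$ is strictly decreasing for $d\ge d_3$.

In both cases $\delta<d_2$, and $0<\theta_m(a,t)<\theta_3(a,t)\le\Theta$ for $m\ge4$. Finally, $G_m/H_m\to1$ as $m+|\xi|\to\infty$, so $\theta_m\to0$. The strict inequalities in Steps 2 and 3 are therefore uniform. Together with \eqref{eq:xi}, they prove \eqref{eq:gap}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

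\subsection{A weighted estimate at the critical exponent}

Fix $1<K<K_n^*$. Let $b$, $t$ and $\beta$ be the values corresponding to $a=\gamma$. Note that $0<2b=n-2+2\gamma<n$.

\begin{proposition}\label{prop:weight}
There is a field $W$ of nonnegative symmetric $n\times n$ matrices, with $|W(x)|\le C|x|^{-2b}$, such that every compatible $X\in C_c^\infty(\R^n)$ satisfies
\begin{equation}\label{eq:weight}
\int_{\R^n}\sum_{i,l}W_{il}\,Q(\partial_iX,\partial_lX)\dd x\ge c\int_{1<|x|<2}|DX|^2\dd x.
\end{equation}
\end{proposition}
\begin{proof}
We may take $N=1$. Recall that $j=\min\{m,2\}$. By \eqref{eq:GH}, $G_m$ and $H_m$ are comparable to $(m^2+\xi^2)^j$, uniformly in $m$ and $\xi$. When $\det S_m\ge0$, the least eigenvalue of $S_m$ is at least $\det S_m/\tr S_m$. Hence \eqref{eq:gamma}, \eqref{eq:determinant} and Lemmas~\ref{lem:Theta}(ii) and \ref{lem:modes} give
\begin{align}
S_m(\gamma+i\xi,t)&\ge c(m^2+\xi^2)^2I&&(m\ge4),\label{eq:high}\\
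S_m(\gamma+i\xi,t)&\ge c(\xi^2+\xi^{2j})I&&(m\le3),\label{eq:low}\\
S_m^\eta:=S_m(\gamma-\eta,t+\beta\eta)&\ge c\eta I&&(m\le3,\ \eta\ge0\text{ small}).\label{eq:shift}
\end{align}

For a small $\varepsilon>0$, to be fixed below, set
\[
\eta(s)=\varepsilon e^{-\varepsilon|s|},\qquad\chi(s)=\exp\int_0^s\eta.
\]
Then $0<\eta\le\varepsilon$, $|\eta'|=\varepsilon\eta$ almost everywhere, and $e^{-1}\le\chi\le e$. Define
\[
W(e^s\omega)=e^{-2bs}\chi(s)^2\bigl[I-\omega\otimes\omega+(t+\beta\eta(s))\,\omega\otimes\omega\bigr].
\]
Up to the area of the sphere, the left side of \eqref{eq:weight} equals
\[
\int_\R e^{-2\gamma s}\chi^2\int_{S^{n-1}}\bigl[Q(\nabla_SX)+(t+\beta\eta)Q(\partial X)\bigr]\dd\omega\dd s.
\]
We use the splitting of Section~\ref{subsec:symbol}. On $\R\omega$ and on $\mathcal T$ only one of $p,\sigma$ is present, so $Q$ is the squared norm and these parts satisfy the required bound.

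For a mode of degree $m\ge1$, put $z=e^{-\gamma s}\chi y$. Since $\gamma<1$, we have $z\in H^2(\R)$. Moreover,
\[
\widetilde Z:=e^{-\gamma s}\chi Z=\LL_m(\partial+\gamma-\eta)z.
\]
Because $\eta$ is bounded below on $[0,\log2]$, it suffices to prove, uniformly in $m$, that
\begin{equation}\label{eq:modewise}
I_m:=\int_\R q_{t+\beta\eta}(\widetilde Z)\dd s\ge c\int_\R\eta|\widetilde Z|^2\dd s.
\end{equation}
Let $I_m^0=\int q_t(\LL_m(\partial+\gamma)z)\dd s$. By Plancherel's theorem, $I_m^0$ is the quadratic form in $z$ with symbol $S_m(\gamma+i\xi,t)$.

Let $m\ge4$, and put $\|z\|^2=\int(m^4|z|^2+m^2|z'|^2+|z''|^2)$. The bounds on the coefficients of $\LL_m$ give $\int|\widetilde Z|^2\le C\|z\|^2$ and $|I_m-I_m^0|\le C\varepsilon\|z\|^2$. By \eqref{eq:high}, $I_m^0\ge c\|z\|^2$. This proves \eqref{eq:modewise} for small $\varepsilon$.

Let $m\le3$. Write $|\dot z|^2=\sum_{i=1}^j|z^{(i)}|^2$ and $S[z]=\langle Sz,z\rangle$. The symbol is a polynomial of degree $j$ in $\xi^2$, so
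\[
S_m(\gamma+i\xi,t)\ge S_m^0-C(\xi^2+\xi^{2j})I.
\]
A convex combination of this inequality and \eqref{eq:low} gives a fixed $\kappa\in(0,1)$ such that
\[
I_m^0\ge\kappa\int S_m^0[z]+c\int|\dot z|^2.
\]
Now compare the integrands of $I_m$ and $I_m^0$. In their difference, the terms containing neither $\eta'$ nor a derivative of $z$ add up to $S_m^\eta[z]-S_m^0[z]$. The other terms are bounded by
\[
C\varepsilon\eta|z|^2+C\eta(|z|+|\dot z|)|\dot z|\le C\sqrt\varepsilon\,\bigl(\eta|z|^2+|\dot z|^2\bigr).
\]
By Taylor's formula and \eqref{eq:shift},
\[
\kappa S_m^0+S_m^\eta-S_m^0=\kappa S_m^{\eta/\kappa}+O(\eta^2)\ge(c-C\varepsilon)\eta I.
\]
For small $\varepsilon$ we conclude that $I_m\ge c\int(\eta|z|^2+|\dot z|^2)$. This implies \eqref{eq:modewise}, since $|\widetilde Z|\le C(|z|+|\dot z|)$.
\end{proof}

\subsection{Energy decay}

\begin{proof}[Proof of Theorem~\ref{thm:directional}]
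Center the balls at zero, and let $\widetilde X$ be given by Lemma~\ref{lem:cutoff}. Its mollifications $X_k$ are smooth, compatible and compactly supported. Since $2b<n$,
\[
\int_{B_{R/4}}\int_{\R^n}|x-x_0|^{-2b}\,|DX_k-D\widetilde X|^2\dd x\dd x_0\longrightarrow0,
\]
and the corresponding integral of $|D\widetilde X|^2$ is finite. After passing to a subsequence, $DX_k\to D\widetilde X$ in $L^2(|x-x_0|^{-2b}\dd x)$ for almost every $x_0\in B_{R/4}$.

Fix such an $x_0$ and $0<\rho\le R/8$. A translate and dilate of \eqref{eq:weight} then holds for $\widetilde X$, with the weight $\rho^{-2b}W((x-x_0)/\rho)$. This weight is nonnegative and bounded by $C|x-x_0|^{-2b}$. In $B_{R/2}$ the integrand is nonpositive, by \eqref{eq:directional} applied to the eigenvectors of the weight. Outside $B_{R/2}$ the weight is at most $CR^{-2b}$. Therefore
\[
\rho^{-2b}\int_{\rho<|x-x_0|<2\rho}|DX|^2\dd x\le CR^{-2b}\int_{B_R}|DX|^2\dd x.
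\]
Let $x_0\to0$ and sum over $\rho=r/2,r/4,\dots$. As $b>0$, this gives \eqref{eq:decay} for $r\le R/4$. For $r>R/4$ the estimate is immediate.
\end{proof}

\subsection{Extremal minimizers}

We first recover an integrand from its prescribed derivatives.

\begin{lemma}\label{lem:interpolation}
Let $X_i=(p_i,\sigma_i)$ be a family of pairs in $\R^{N\times n}$ such that
\[
Q(X_i-X_l)\le0,\qquad\langle p_i,\sigma_l\rangle=\langle p_l,\sigma_i\rangle\qquad\text{for all }i,l.
\]
Then there is $F$ with $K^{-1}I\le D^2F\le KI$ and $DF(p_i)=\sigma_i$. It is invariant under every orthogonal map of $\R^{N\times n}$ which preserves the family. It is homogeneous of degree two if the family is invariant under multiplication by positive scalars.
\end{lemma}
\begin{proof}
Put $g_i=\sigma_i-p_i/K$ and $J=K-K^{-1}$. Define
\[
\Psi(q)=\sup_i\Bigl\{\tfrac12\langle p_i,g_i\rangle+\langle p_i,q-g_i\rangle+\frac{|q-g_i|^2}{2J}\Bigr\}.
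\]
At $q=g_l$, the $i$th term minus the $l$th term equals
\[
-\tfrac12\langle p_i-p_l,g_i-g_l\rangle+\frac{|g_i-g_l|^2}{2J}=\frac{Q(X_i-X_l)}{2J}\le0.
\]
Thus $\Psi(g_l)$ is finite and $p_l\in\partial\Psi(g_l)$. The function $\Psi-|q|^2/(2J)$ is convex and lower semicontinuous. Hence the Legendre transform $\Psi^*$ is finite, $0\le D^2\Psi^*\le JI$, and $D\Psi^*(p_l)=g_l$. Take $F(P)=\Psi^*(P)+|P|^2/(2K)$. The invariance properties follow from the formula.
\end{proof}

Let $D_m$ be the dimension of the space of spherical harmonics of degree $m$. Then $D_1=n$ and $n+D_2=n(n+3)/2-1$.

\begin{proposition}\label{prop:example}
Let $1-n/2<a<1$, and define $K>1$ by $2K/(K^2-1)=\Theta(a)$. Choose $m\in\{2,3\}$ with $\theta_m(a,t(a))=\Theta(a)$, and let $N=n+D_m$. There is $F$ with $K^{-1}I\le D^2F\le KI$ which has a nonaffine local minimizer $u:\R^n\to\R^N$, homogeneous of degree $1+a$ and smooth away from zero.

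If $a<0$ and $K'>K$, the same map is a local minimizer in $B_1$ for an integrand $F\in C^\infty$ with $(K')^{-1}I\le D^2F\le K'I$.
\end{proposition}
\begin{proof}
\emph{Step 1: two blocks.} Suppose first that $a\ne0$, and let $t=t(a)$. For $l\in\{1,m\}$, the matrix $S_l(a,t)$ is singular by \eqref{eq:determinant}. Choose a real null vector $(\varphi_l,\psi_l)\ne0$. By \eqref{eq:symbol}, the product $\varphi_l\psi_l$ has the sign of $\theta_l$. It is therefore negative for $l=1$ and positive for $l=m$.

Let $Y^{(l)}:S^{n-1}\to\R^{D_l}$ have as components an orthonormal basis of spherical harmonics of degree $l$. Apply \eqref{eq:potentials} to each component, with $(\varphi,\psi)=e^{as}(\varphi_l,\psi_l)$. This gives a compatible pair $X^{(l)}=(Du^{(l)},\sigma^{(l)})$ on $\R^n\setminus\{0\}$, where
\[
u^{(l)}=\varphi_l|x|^{1+a}Y^{(l)}(\omega).
\]
Its coordinates \eqref{eq:coordinates} are $e^{as}X_\pm$ with constant $X_\pm$. Put $e_\pm=Q(X_\pm)$. The choice of a null vector means that
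\begin{equation}\label{eq:null}
(\ell_{l-1}+ta^2)e_-+(\ell_{l+1}+ta^2)e_+=0.
\end{equation}

Let $C_i$ be the zonal polynomial of degree $i$, normalized by $C_i(1)=1$. It has the parity of $i$ and a positive leading coefficient, and $C_i'(1)=\ell_i/(n-1)$. Sum $E^\pm(\omega)\cdot E^\pm(\omega')$ over the basis. The result is invariant under $O(n)$ and is a spherical harmonic of degree $l\pm1$ in each variable. It therefore equals $D_lC_{l\pm1}(\omega\cdot\omega')$. The sum of $E^-(\omega)\cdot E^+(\omega')$ vanishes, because it is invariant and has different degrees in the two variables. Consequently, $\langle Du^{(l)}(x),\sigma^{(l)}(x')\rangle$ is symmetric in $x,x'$, and
\[
Q\bigl(X^{(l)}(x),X^{(l)}(x')\bigr)=(|x||x'|)^a\,\KK_l(\omega\cdot\omega'),\qquad
\KK_l=D_l(e_-C_{l-1}+e_+C_{l+1}).
\]
Equation \eqref{eq:null} becomes
\begin{equation}\label{eq:null2}
(n-1)\KK_l'(1)+ta^2\KK_l(1)=0.
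\end{equation}

For $l=m$, \eqref{eq:coordinates} gives $p_+\sigma_+<0$, so $e_+>0$. By \eqref{eq:null}, $e_-<-e_+$. For $l=1$, it gives $p_-\sigma_-<0$, so $e_->0$ and $e_+>-e_-$. Thus
\begin{equation}\label{eq:signs}
\KK_m(1)<0<\KK_1(1).
\end{equation}
If $a=0$, keep the block of degree $m$, and take $u^{(1)}=x$ and $\sigma^{(1)}=0$. Then $\KK_1\equiv n$. The symmetry property, \eqref{eq:null2} and \eqref{eq:signs} remain valid.

\emph{Step 2: the integrand.} Rescale the first block so that $\KK=\KK_1+\KK_m$ vanishes at $1$. By \eqref{eq:null2}, also $\KK'(1)=0$. We claim that $\KK\ge0$ on $[-1,1]$.

If $m=2$, then $\KK$ is a cubic with positive leading coefficient. Hence $\KK(\zeta)/(1-\zeta)^2$ is an increasing affine function. It is positive at $-1$, because $\KK(-1)=\KK_1(1)-\KK_2(1)>0$. If $m=3$, then $\KK$ is an even quartic with positive leading coefficient, so it is a positive multiple of $(1-\zeta^2)^2$. This proves the claim.

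Stack the two blocks to form $u$ and $X=(Du,\sigma)$. For $x,x'\ne0$,
\begin{equation}\label{eq:pairs}
Q\bigl(X(x)-X(x')\bigr)=-2(|x||x'|)^a\,\KK(\omega\cdot\omega')\le0.
\end{equation}
Lemma~\ref{lem:interpolation} provides $F$ with $DF(Du)=\sigma$. Since $a>1-n/2\ge1-n$, we have $u\in W^{1,2}_{\loc}(\R^n)$ and $\diver\sigma=0$ across the origin. By convexity, $u$ is a local minimizer.

\emph{Step 3: smoothing.} Let $a<0$. For $O\in O(n)$, we have $u(Ox)=T_Ou(x)$, where $T_O$ is orthogonal and preserves the two blocks. By Lemma~\ref{lem:interpolation}, $F$ is homogeneous of degree two and invariant under $P\mapsto T_OPO^{-1}$.

Let $\phi_\varepsilon$ be a smooth probability density on the linear maps $T$ of $\R^{N\times n}$. Assume that it depends only on the Frobenius norm $|T-I|$ and is supported where $|T-I|<\varepsilon$. Put
\[
F_\varepsilon(P)=\int F(TP)\,\phi_\varepsilon(T)\dd T.
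\]
This function has the same homogeneity and invariance as $F$, and
\[
(1-\varepsilon)^2K^{-1}I\le D^2F_\varepsilon\le(1+\varepsilon)^2KI.
\]
It is smooth near each $P_0\ne0$. Indeed, write $P=SP_0$ with $S$ invertible and depending smoothly on $P$, and take $TS$ as the variable of integration. Also $DF_\varepsilon\to DF$ locally uniformly as $\varepsilon\to0$.

The norm $|Du|$ is a positive multiple of $|x|^a$. Hence $\diver DF_\varepsilon(Du)$ is smooth away from zero, homogeneous of degree $a-1$, and equivariant. A spherical harmonic of given degree fixed by $O(n-1)$ is unique up to a scalar. The $l$th block of this divergence is therefore $c_l|x|^{-2}u^{(l)}$ for a constant $c_l$. Pairing with a test function shows that $c_l\to0$ as $\varepsilon\to0$. On the other hand,
\[
\Delta u^{(l)}=-(d_l+\nu)|x|^{-2}u^{(l)},\qquad d_l+\nu=(l+n-1+a)(l-1-a)>0.
\]
Let $P^{(l)}$ denote the $l$th block of rows of $P$, and set
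\[
\widehat F(P)=F_\varepsilon(P)+\sum_{l\in\{1,m\}}\frac{c_l}{2(d_l+\nu)}|P^{(l)}|^2.
\]
Then $\diver D\widehat F(Du)=0$ away from the origin, and hence across it.

It remains to remove the singularity at $P=0$. Let $r_0=\inf_{B_1}|Du|>0$. Choose a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. The function
\[
\tfrac12|P|^2+\zeta\bigl(\varepsilon\log(|P|/r_0)\bigr)\bigl(\widehat F(P)-\tfrac12|P|^2\bigr)
\]
is smooth and agrees with $\widehat F$ for $|P|\ge r_0$. Up to an error $O(\varepsilon)$, its Hessian is a convex combination of $I$ and $D^2\widehat F$. For small $\varepsilon$ it is the required integrand.
\end{proof}

The examples extend to any larger $N$: add zero components to $u$, and add to $F$ half the squared norm of the new rows.

\subsection{The optimal exponent and the critical ratio}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:difference} and Theorem~\ref{thm:directional} to $X=(Du,A(Du))$. Poincar\'e's inequality gives
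\[
\int_{B_r}|X-X_{B_r}|^2\dd x\le C'r^{n+2\gamma},
\]
locally uniformly in the center, where $X_{B_r}$ is the mean and $C'$ depends on the solution. If $\gamma>0$, Campanato's criterion gives $X\in C^{0,\gamma}_{\loc}$. If $\gamma=0$, the estimate says that $X\in\mathrm{BMO}_{\loc}$. If $\gamma<0$, summation over dyadic radii gives $|X_{B_r}|\le C'r^\gamma$, and thus $\int_{B_r}|Du|^2\le C'r^{n+2\gamma}$. Morrey's Dirichlet growth theorem yields $u\in C^{0,1+\gamma}_{\loc}$. For these two criteria, see \cite[Chapter III]{Giaquinta}.

Assertion (i) is Proposition~\ref{prop:example} with $a=\gamma$. For (ii), take $a=-1$ if $K=K_n^*$. If $K>K_n^*$, take $a<-1$ so close to $-1$ that $\Theta(a)>2K/(K^2-1)$, and use the second part of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Divide $F$ by $\sqrt{\lambda\Lambda}$, and put $K=\sqrt{\Lambda/\lambda}$. By Lemma~\ref{lem:modes} and \eqref{eq:theta},
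\[
\Theta(0)^2=\theta_2(0,t(0))^2=\frac{2n(n-2)^2}{3(n^2-1)}.
\]
Moreover,
\[
1+\Bigl(\frac{2K}{K^2-1}\Bigr)^2=\Bigl(\frac{\Lambda+\lambda}{\Lambda-\lambda}\Bigr)^2.
\]
Thus $\varkappa<1$ is equivalent to $2K/(K^2-1)>\Theta(0)$. In this case $K<K_n^*$ and $\gamma>0$, so Theorem~\ref{thm:main} applies. For smooth $F$, Schauder theory then gives smoothness of $u$. This proves (i).

Part (ii) is Proposition~\ref{prop:example} with $a=0$ and $m=2$. For (iii), choose $a<0$ so close to zero that $\Theta(a)>2K/(K^2-1)$ and that $\theta_3<\theta_2$ still holds at $(a,t(a))$. The second part of the proposition, with $m=2$, gives the required integrand.
\end{proof}

\subsection{Beltrami systems and entire solutions}

\begin{proof}[Proof of Corollary~\ref{cor:beltrami}]
Write $f=u+iv$ with $u,v$ taking values in $\R^N$. Put $p=Du$ and $\sigma=(v_y,-v_x)$. If each row is identified with a complex number, then
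\[
2\overline{f_z}=p+\sigma,\qquad2f_{\bar z}=p-\sigma.
\]
The inequality $Q(p,\sigma)\le0$ is equivalent to $|p-\sigma|\le k|p+\sigma|$. Hence Lemma~\ref{lem:difference} and Theorem~\ref{thm:directional} apply to $X=(p,\sigma)$, and $X\in C^{0,\gamma}_{\loc}$ as above.

Conversely, the pair in Proposition~\ref{prop:example} has $m=2$ and $N=4$, and it defines a map $f$ in this way. By \eqref{eq:pairs}, $f_{\bar z}$ is a $k$-Lipschitz function of $f_z$. Kirszbraun's theorem extends this function to $\C^4$, which proves optimality.

For $n=2$, we have $\theta_m=(\varrho_m^{1/2}-\varrho_m^{-1/2})/2$ and $2K/(K^2-1)=(k^{-1}-k)/2$. Thus $\varrho_1=k^2$ and $\varrho_2=k^{-2}$, that is,
\[
t=\frac{4k^2}{(2+\gamma)^2-k^2\gamma^2},\qquad
k^2(3+\gamma)^2(1+t\gamma^2)=(1-\gamma)^2(9+t\gamma^2).
\]
Eliminating $t$ gives the stated equation. Since $t\gamma^2>0$, we also obtain $k(3+\gamma)<3(1-\gamma)$, which is $\gamma<3/(2K+1)$.
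\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
By \eqref{eq:ellipticity}, $Q(Du,A(Du)-A(0))\le0$. Testing the equation with $u$ times the square of a cutoff gives $\int_{B_{2R}}|Du|^2\le CR^{-2}\int_{B_{4R}}|u|^2$. Combining this with \eqref{eq:caccioppoli} and \eqref{eq:decay}, we obtain
\[
\int_{B_r}|D^2u|^2\dd x\le Cr^{n-2+2\gamma}R^{-n-2-2\gamma}\int_{B_{4R}}|u|^2\dd x.
\]
The right side tends to zero as $R\to\infty$, so $D^2u=0$.
\end{proof}

\end{document}
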